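# The cylindrical capacity of a convex body is its minimal action

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, the cylindrical capacity of a convex body equals the minimal action of a closed characteristic on its boundary. This was known in dimensions two and four. We also show that all normalized symplectic capacities of a centrally symmetric convex body agree up to a factor 4, in every dimension. For arbitrary convex bodies in $\mathbb R^{2n}$ we lower Viterbo's factor $4n^2$ to $8n+4$. The proofs construct symplectic embeddings from the dual action principle for twisted characteristics of Jin and Lu.

## 1. Introduction

Let $Z(a)=\{\pi(q_1^2+p_1^2)<a\}\subset\mathbb R^{2n}$. The *cylindrical capacity* $c_Z(K)$ is the infimum of those $a$ for which a symplectomorphism of $\mathbb R^{2n}$ maps $K$ into $Z(a)$. The *Gromov width* $c_G(K)$ is the supremum of those $a$ for which the ball $\{\pi|z|^2<a\}$ embeds symplectically into $K$. Every normalized symplectic capacity lies between $c_G$ and $c_Z$.

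On a convex body $K$, the Ekeland–Hofer and Hofer–Zehnder capacities both equal the minimal action $c_{EHZ}(K)$ of a generalized closed characteristic on $\partial K$ [EH, HZ]. Thus
$$c_G(K)\le c_{EHZ}(K)\le c_Z(K).$$

The strong Viterbo conjecture asserted that both inequalities are equalities. Haim-Kislev and Ostrover [HKO] showed that the first can be strict. This leaves two questions. Is the second inequality always an equality? Is $c_Z/c_G$ bounded by an absolute constant [GO, Question 1.3]?

### Previous results

To our knowledge, the best previous results are the following.

* Abbondandolo, Edtmair and Kang [AEK] proved that $c_Z=c_{EHZ}$ for convex bodies in $\mathbb R^4$. Their proof uses holomorphic curves, disk-like global surfaces of section and an embedding theorem of Edtmair [Ed]. It is specific to dimension four.
* In higher dimensions, equality was known for special classes. These include $S^1$-invariant bodies [GHR], smooth bodies close to a ball [ABE], and products $B\times B^\circ$ with $B=-B$ [AKO].
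* Gluskin and Ostrover [GO] proved that $c_Z(K)\le4c_{EHZ}(K)$ when $K=-K$.
* Viterbo [V] proved that $c_Z\le 4n^2c_G$ on convex bodies. His argument, by John's theorem, gives the factor $2n$ when $K=-K$.
* A recent preprint of OpenAI [O] proves that
$$c_G(\operatorname{int}B\times\operatorname{int}B^\circ)=4\quad\text{for every convex body }B=-B\subset\mathbb R^n. \tag{1}$$
It is stated there for $n\ge2$. The case $n=1$ is elementary.

### New results

**Theorem 1.** *For every $n$ and every convex body $K\subset\mathbb R^{2n}$,*
$$c_Z(K)=c_{EHZ}(K).$$

So the minimal action is the only obstruction to squeezing a convex body into a cylinder. Hofer's displacement energy lies between these two capacities [Ho], so it too equals $c_{EHZ}$ on convex bodies.

**Theorem 2.** *Let $K=-K\subset\mathbb R^{2n}$ be a convex body. Put $c=c_{EHZ}(K)$ and $B=\{p\in\mathbb R^n:(0,p)\in K\}$. For every $0<\kappa<1$, some smooth shear $(q,p)\mapsto(q,p+\nabla u(q))$ maps $\kappa\,(\tfrac c8B^\circ\times\tfrac12B)$ into $K$. Consequently*
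$$c_Z(K)\le4\,c_G(K).$$

**Theorem 3.** *Every convex body $K\subset\mathbb R^{2n}$ satisfies $c_Z(K)\le(8n+4)\,c_G(K)$.*

Theorem 1 settles the first question. Theorem 2 settles the second for centrally symmetric bodies. We do not obtain an absolute constant without symmetry, and we do not decide whether $c_G=c_Z$ for symmetric bodies. The result (1) is used only for the Gromov width bounds in Theorems 2 and 3.

### Method

Jin and Lu [JL], extending Clarke's duality [C], attach a capacity $c^\Psi$ to characteristic arcs that close up only after a symplectic matrix $\Psi$ is applied. They show that the arcs of least action minimize a dual action functional. We use this minimality to build embeddings in two ways.

First, minimality forces every triangle inscribed in such an arc to have positive symplectic area. The chords from one endpoint then define a fan of hyperplanes, which we straighten into a cylinder. This works for every $\Psi$, and the case $\Psi=I$ gives Theorem 1.

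Second, the dual action inequality for $\Psi=-I$ yields a convex generating function, and from it a large Lagrangian graph inside $K$. This gives Theorems 2 and 3.

## 2. The twisted dual action principle

Write $J(q,p)=(-p,q)$ and $\omega(u,v)=\langle Ju,v\rangle$, so that $\omega=\sum dq_i\wedge dp_i$. The Hamiltonian vector field $X_F=J\nabla F$ satisfies $dF=\omega(\cdot,X_F)$. For a path $z$ and a convex body $K$, put
$$A(z)=\frac12\int\omega(z,\dot z),\qquad h_K(v)=\max_{x\in K}\omega(x,v),\qquad \ell_K(z)=\int h_K(\dot z).$$

Suppose $0\in\operatorname{int}K$. Let $H$ be the square of the gauge function of $K$, and let
$$H^\#(v)=\sup_x\big(\omega(x,v)-H(x)\big)=\tfrac14h_K(v)^2 .$$
By Legendre duality, $H(x)=\sup_v(\omega(x,v)-H^\#(v))$.

For $\Psi\in\mathrm{Sp}(2n)$, let $c^\Psi(K)$ be the least $T>0$ for which there is a path $\gamma:[0,T]\to\partial K$ with $\dot\gamma\in J\partial H(\gamma)$ and $\gamma(T)=\Psi\gamma(0)$. Such a path with $T=c^\Psi(K)$ is called a *$\Psi$-carrier*. Its action is $T$. In particular $c^I=c_{EHZ}$.

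**The principle** ([JL, Theorem 1.4, Remark 1.5, §3.1]; for $\Psi=I$ see [C, HZ]). *Carriers exist. Every $z\in W^{1,2}([0,1],\mathbb R^{2n})$ with $z(1)=\Psi z(0)$ satisfies*
$$c^\Psi(K)\,A(z)\le\int_0^1H^\#(\dot z). \tag{2}$$
*Equality holds for $z(s)=\gamma(Ts)$ when $\gamma$ is a carrier. Every nonconstant $z$ attaining equality solves $\dot z\in J\partial H(c^\Psi(K)z+z_*)$ for a constant vector $z_*$. In particular, it is $C^1$ when $\partial K$ is smooth.*

Reparametrizing by constant speed gives
$$c^\Psi(K)=\min\Big\{\frac{\ell_K(z)^2}{4A(z)}:\ z(1)=\Psi z(0),\ A(z)>0\Big\}. \tag{3}$$
For $\Psi=I$ both sides are invariant under translations of $K$. So in that case (3) holds for every convex body.

**Lemma 4.** *Let $K$ be smooth and strictly convex with $0\in\operatorname{int}K$, and let $\gamma:[0,T]\to\partial K$ be a $\Psi$-carrier. If $0\le r<s<t\le T$ and $\gamma_r\ne\gamma_t$, then*
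$$\omega(\gamma_s-\gamma_r,\gamma_t-\gamma_r)>0 .$$
*Moreover, $\gamma_s\neq\gamma_0$ for $0<s<T$.*

*Proof.* We rearrange the velocity, as Haim-Kislev does for polytopes [HK]. Put $v=\gamma_s-\gamma_r$ and $w=\gamma_t-\gamma_s$. Replace $\gamma|_{[r,t]}$ by the arc $\gamma|_{[s,t]}-v$ followed by the arc $\gamma|_{[r,s]}+w$. The new path $\tilde\gamma$ has the same endpoints as $\gamma$, and $\int H^\#(\dot{\tilde\gamma})=\int H^\#(\dot\gamma)$. Its action is
$$A(\tilde\gamma)=A(\gamma)-\tfrac12\omega(v,w)+\tfrac12\omega(w,v)=A(\gamma)-\omega(v,w).$$

Suppose $\omega(v,w)\le0$. Then $\tilde\gamma$, rescaled to $[0,1]$, attains equality in (2), so it is $C^1$. At the junction of the two moved arcs, its one-sided velocities are $X_H(\gamma_t)$ and $X_H(\gamma_r)$. These differ by strict convexity, a contradiction. Hence $\omega(v,v+w)=\omega(v,w)>0$.

If $\gamma_s=\gamma_0$ for some $0<s<T$, the inequality would fail for $r=0$ and $t$ slightly larger than $s$. ∎

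## 3. Straightening a fan of hyperplanes

The next proposition is the main construction.

**Proposition 5.** *Let $\Gamma:[s_0,s_1]\to\mathbb R^{2n}$ be a smooth curve, and put $a(s)=\omega(\Gamma_s,\dot\Gamma_s)$. Assume:*

(a) *$a>0$, and $\omega(\Gamma_\sigma,\Gamma_s)>0$ whenever $\sigma<s$;*

(b) *some linear function is positive at every point of $\Gamma$.*

*Let $X\subset\mathbb R^{2n}$ be a compact set such that every $z\in X$ satisfies:*

(c) *$\omega(z,\Gamma_{s_0})<0<\omega(z,\Gamma_{s_1})$;*

(d) *$\omega(z,\dot\Gamma_s)\le a(s)$ for all $s$.*

*Then for every $\eta>0$, a neighbourhood of $X$ embeds symplectically into $Z(A(\Gamma)+\eta)$.*

By (c), each $z\in X$ lies on at least one of the hyperplanes $\omega(\cdot,\Gamma_s)=0$. We would like to use the first such $s$ as a coordinate, but it is discontinuous in $z$. We therefore smooth it, and use (a) to show that the Hamiltonian flow of the smoothed function crosses $X$ in time at most about $a(s)/2$.

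*Proof.* Choose linear symplectic coordinates $(q_1,p_1,\zeta)\in\mathbb R^2\times\mathbb R^{2n-2}$ in which the function in (b) is $p_1$. Write $\omega=dq_1\wedge dp_1+\omega'$. Fix $M$ such that $|\Gamma_s|\le Mp_1(\Gamma_s)$ for all $s$.

The function
$$k(\sigma,s)=\frac{\omega(\Gamma_\sigma,\Gamma_s)}{s-\sigma}\qquad(\sigma<s)$$
extends continuously to the diagonal, with $k(s,s)=a(s)$. By (a) and compactness, $k\ge k_0$ for some $k_0>0$.

**Step 1: the function $F$.** Put $x_\sigma(z)=\omega(z,\Gamma_\sigma)$. For $\varepsilon>0$ define
$$\Theta(s,z)=\frac1\varepsilon\int_{s_0}^s e^{x_\sigma(z)/\varepsilon}\,d\sigma,\qquad U=\{z:\Theta(s_1,z)>1\}.$$
Since $\partial_s\Theta>0$, the equation $\Theta(F(z),z)=1$ defines a smooth function $F:U\to(s_0,s_1)$.

By (c), the functions $x_\sigma$ are uniformly negative on $X$ for $\sigma$ near $s_0$, and uniformly positive on $X$ for $\sigma$ near $s_1$. Hence there is $s_0'>s_0$, independent of $\varepsilon$, such that for all small $\varepsilon$
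$$X\subset U\qquad\text{and}\qquad F\ge s_0'\ \text{ on }X .$$

For $z\in U$ and $s=F(z)$, let $\mu_z$ be the probability measure $\varepsilon^{-1}e^{x_\sigma(z)/\varepsilon}d\sigma$ on $[s_0,s]$. Put
$$\rho(z)=e^{x_s(z)/\varepsilon},\qquad Y(z)=\frac1{\rho(z)}\int\Gamma_\sigma\,d\mu_z(\sigma).$$
Differentiating $\Theta(F(z),z)=1$ gives
$$dF=\omega(Y,\cdot).$$
So $F$ is constant along $Y$. Therefore the derivative of $\rho$ along $Y$ is
$$Y\rho=\frac\rho\varepsilon\,\omega(Y,\Gamma_s)=\frac1\varepsilon\int\omega(\Gamma_\sigma,\Gamma_s)\,d\mu_z(\sigma). \tag{4}$$
The definition of $Y$ also gives
$$p_1(Y)>0,\qquad |Y|\le Mp_1(Y). \tag{5}$$

**Step 2: symplectic coordinates on $U$.** Each level set $F^{-1}(s)=\{z\in\mathbb R^{2n}:\Theta(s,z)=1\}$ is closed in $\mathbb R^{2n}$. The vector field $Y/p_1(Y)$ is bounded and tangent to these level sets, so it is complete on $U$. Along it, $p_1$ increases at unit speed. Thus every orbit of $Y$ meets $P=U\cap\{p_1=0\}$ exactly once, and does so transversally.

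Let $\pi(z)\in P$ be this point on the orbit of $z$. Let $\tau(z)$ be the signed time that the flow of $Y$ takes from $\pi(z)$ to $z$. Put $\xi=\zeta\circ\pi$. These maps are smooth. We claim that
$$\Phi=(\tau,F,\xi):U\to\mathbb R^2\times\mathbb R^{2n-2}$$
is a symplectic embedding.

The form $\omega-d\tau\wedge dF-\xi^*\omega'$ is closed, and its contraction with $Y$ vanishes. It is therefore the pullback under $\pi$ of its restriction to $P$. That restriction is zero, because $p_1=\tau=0$ and $\xi=\zeta$ on $P$. So $\Phi$ is symplectic.

Next, $\partial x_\sigma/\partial q_1=p_1(\Gamma_\sigma)>0$, so $\Theta(s,\cdot)$ is strictly increasing in $q_1$. Hence $F(z)$ and $\xi(z)$ determine $\pi(z)$, and then $\tau(z)$ determines $z$. So $\Phi$ is injective.

**Step 3: an estimate.** *Given $R,\delta>0$, the following holds for all sufficiently small $\varepsilon$. If $z\in U$, $|z|\le R$ and $s=F(z)\ge s_0'$, then, with $r=\omega(z,\dot\Gamma_s)$,*
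$$\rho\le\max(r,0)+\delta,\qquad (\rho+\delta)\,Y\rho\ge a(s). \tag{6}$$

Substitute $\sigma=s-\varepsilon u$. Then $\mu_z$ becomes a probability density on $0\le u\le(s-s_0)/\varepsilon$, namely
$$m(u)=\rho\,\exp\big(-ru+O(\varepsilon u^2)\big).$$
The implied constant depends only on $R$ and $\Gamma$. Formula (4) becomes
$$Y\rho=\int u\,k(s-\varepsilon u,s)\,m(u)\,du. \tag{7}$$

Suppose (6) fails at points $z_j$ for a sequence $\varepsilon_j\to0$. Pass to a subsequence along which the values of $s$, $r$ and $\rho$ converge to $\bar s$, $\bar r$ and $\bar\rho\in[0,\infty]$.

Since $s\ge s_0'$, the domains of the densities $m_j$ exhaust $[0,\infty)$. The bound $\int_0^1m_j\le1$ gives $\bar\rho<\infty$. So $m_j(u)\to\bar\rho e^{-\bar ru}$ locally uniformly, and the total mass $\bar m$ of the limit is at most $1$. Thus either $\bar\rho=0$ or $0<\bar\rho\le\bar r$. This proves the first inequality of (6) for large $j$.

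For the second inequality there are two cases.

* If $\bar m=1$, then $\bar\rho=\bar r>0$. Fatou's lemma and (7) give
$$\liminf Y\rho\ge a(\bar s)\int_0^\infty u\,\bar\rho e^{-\bar\rho u}\,du=\frac{a(\bar s)}{\bar\rho}>\frac{a(\bar s)}{\bar\rho+\delta}.$$
* If $\bar m<1$, restrict the integral in (7) to $u\ge N$. This gives $\liminf Y\rho\ge k_0N(1-\bar m)$ for every $N$, so $Y\rho\to\infty$.

In both cases (6) holds for large $j$, a contradiction.

**Step 4: the crossing time.** By (5), a segment of an orbit of $Y$ with both endpoints in $X$ has Euclidean length at most $M(\max_Xp_1-\min_Xp_1)$. So all such segments lie in a ball $\{|z|\le R\}$, with $R$ independent of $\varepsilon$. Fix $\delta>0$, and take $\varepsilon$ small enough for Steps 1 and 3.

Suppose two points of $X$ have the same values of $F$ and $\xi$, say $F=s\ge s_0'$. Then they are the endpoints of such a segment, and (6) holds along it. So the positive function $\frac12(\rho+\delta)^2$ grows at rate at least $a(s)$ along the segment. At the final point, (d) and (6) give $\rho\le a(s)+\delta$. The two values of $\tau$ therefore differ by less than
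$$b(s):=\frac{(a(s)+2\delta)^2}{2a(s)} .$$

In other words, the compact set $C=\Phi(X)$ meets each line $\mathbb R\times\{(s,\xi)\}$ in a set of diameter less than $b(s)$.

**Step 5: aligning the slices.** There is a smooth compactly supported function $g(s,\xi)$ such that
$$0<\tau-g(s,\xi)<b(s)\qquad\text{for all }(\tau,s,\xi)\in C .$$
Indeed, by Step 4 and compactness of $C$, a constant works near any given $(s,\xi)$. The condition is convex in $g$, so a partition of unity patches these constants together.

Let $\chi_s$ be the flow on $\mathbb R^{2n-2}$ of the time-dependent Hamiltonian $-g(s,\cdot)$, so that $\omega'(\partial_s\chi_s,\cdot)=d_\xi g$. The map
$$(\tau,s,\xi)\mapsto\big(\tau+g(s,\chi_s(\xi)),\ s,\ \chi_s(\xi)\big)$$
preserves $d\tau\wedge ds+\omega'$, because the two extra terms $d_\xi(g\circ\chi_s)\wedge ds$ and $ds\wedge d_\xi(g\circ\chi_s)$ cancel. Its inverse takes $C$ into $D\times\mathbb R^{2n-2}$, where
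$$D=\{(\tau,s):s_0<s<s_1,\ 0<\tau<b(s)\}.$$

The domain $D$ is symplectomorphic to an open disc of area $\int b$. As $\delta\to0$, this area tends to $\frac12\int a=A(\Gamma)$. ∎

## 4. Proof of Theorem 1

Every twisted carrier now produces an embedding.

**Proposition 6.** *Let $K$ be smooth and strictly convex with $0\in\operatorname{int}K$, and let $\gamma:[0,T]\to\partial K$ be a $\Psi$-carrier. If $\gamma_T=\gamma_0$, put $K_\gamma=\operatorname{int}K$. Otherwise put*
$$K_\gamma=\{z\in\operatorname{int}K:\ \omega(z-\gamma_0,\gamma_T-\gamma_0)>0\}.$$
*Then for every $\eta>0$, each compact subset of $K_\gamma$ has a neighbourhood that embeds symplectically into*
$$Z\big(c^\Psi(K)-\tfrac12\omega(\gamma_0,\gamma_T)+\eta\big).$$

*Proof.* Let $X$ be the given compact set translated by $-\gamma_0$. Put $\Gamma_s=\gamma_s-\gamma_0$ on an interval $[s_0,s_1]\subset(0,T)$. By strict convexity,
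$$\omega(z-\gamma_s,\dot\gamma_s)=dH_{\gamma_s}(z-\gamma_s)<0\qquad\text{for }z\in K\setminus\{\gamma_s\}. \tag{8}$$
We check the hypotheses of Proposition 5. Recall from Lemma 4 that $\gamma_s\ne\gamma_0$ for $0<s<T$.

(a) Taking $z=\gamma_0$ in (8) gives $a(s)>0$. The rest is Lemma 4 with $r=0$.

(b) By (8) at $s=0$, the linear function $-dH_{\gamma_0}$ is positive on $\Gamma$.

(c) As $s_0\to0$ we have $\Gamma_{s_0}/s_0\to\dot\gamma_0$. By (8), $\omega(\cdot,\dot\gamma_0)$ is negative on the compact set $X$. So the first inequality holds for small $s_0$. If $\gamma_T=\gamma_0$, then $\Gamma_{s_1}/(T-s_1)\to-\dot\gamma_0$ as $s_1\to T$. Otherwise $\Gamma_{s_1}\to\gamma_T-\gamma_0$. In either case the second inequality holds for $s_1$ near $T$.

(d) By (8), $\omega(z-\gamma_0,\dot\gamma_s)\le\omega(\gamma_s-\gamma_0,\dot\gamma_s)=a(s)$ for all $z\in K$.

Finally, since $a>0$ on $(0,T)$,
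$$A(\Gamma)\le\frac12\int_0^T\omega(\gamma-\gamma_0,\dot\gamma)=c^\Psi(K)-\tfrac12\omega(\gamma_0,\gamma_T).\qquad∎$$

*Proof of Theorem 1.* Assume $0\in\operatorname{int}K$ and let $\eta>0$. Choose a smooth strictly convex body $K'$ with $K\subset\operatorname{int}K'$ and $K'\subset(1+\eta)K$.

Apply Proposition 6 to $K'$ with $\Psi=I$. It shows that a neighbourhood of $K$ embeds symplectically into $Z(c_{EHZ}(K')+\eta)$. Since $K$ is compact and convex, the restriction of this embedding to $K$ extends to a symplectomorphism of $\mathbb R^{2n}$, by the extension after restriction principle [EH]. Hence
$$c_Z(K)\le(1+\eta)^2c_{EHZ}(K)+\eta .$$
Let $\eta\to0$. The opposite inequality was recalled in the introduction. ∎

**Remark.** Affine symplectic maps do not give Theorem 1, even up to a constant factor. Let $N=2n+1$, and put
$$v_j=\sqrt{2/N}\,\big(e^{2\pi ijm/N}\big)_{m=1}^n\in\mathbb C^n,\qquad K=\{z:\omega(z,v_j)\le1\text{ for }j=1,\dots,N\}.$$
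The closed polygon with edges $v_1,\dots,v_N$ has $\ell_K\le N$ and action $\frac12\sum_{m=1}^n\cot(\pi m/N)$. By (3), $c_{EHZ}(K)=O(N/\log N)$.

On the other hand, $\langle v_j,v_k\rangle=\delta_{jk}-1/N$, so $K$ is the regular simplex with vertices $NJv_j$. Every linear function of norm one has mean $0$ and variance $N$ on these vertices. So $K$ has width at least $2\sqrt N$ in every direction. If two linear functions have Poisson bracket $1$, one of them has norm at least $1$. Hence an affine symplectic map can take $K$ into $Z(a)$ only if $a\ge\pi N$.

## 5. Proof of Theorem 2

In this section $0\in\operatorname{int}K$ and $T=c^{-I}(K)$. For an $L^2$ function $v$ from an interval to $\mathbb R^{2n}$, put
$$\bar v=\int v,\qquad Q(v)=\frac12\iint_{r<s}\omega(v_r,v_s)\,dr\,ds .$$
The primitive $z$ of $v$ that starts at $-\bar v/2$ ends at $\bar v/2$, and it satisfies $A(z)=Q(v)$. So (2) with $\Psi=-I$ says that
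$$\Delta(v):=\frac1T\int_0^1H^\#(v)-Q(v)\ge0\qquad\text{for all }v\in L^2([0,1],\mathbb R^{2n}). \tag{9}$$
Unlike in the periodic problem, there is no constraint on $v$. This is what makes the next construction possible.

**Lemma 7.** *There is a convex, positively $2$-homogeneous function $S:\mathbb R^{2n}\to\mathbb R$ with $S\ge\frac T2H$ such that*
$$H(x\pm y)\le\frac4TS(x)\qquad\text{whenever }y\in\tfrac12J\partial S(x). \tag{10}$$

*Proof.* For $0<t<T$ define
$$S_t(x)=\sup_{v\in L^2([0,t])}\Big\{\omega(x,\bar v)+Q(v)-\int_0^tH^\#(v)\Big\}.$$
This is the dual action problem for arcs whose endpoints are exchanged by the reflection in $x$. It is a variational version of Poincaré's midpoint generating function.

The function $S_t$ is convex and positively $2$-homogeneous. Taking $v$ constant shows that $S_t\ge tH$.

Put $\lambda(t)=1/t-1/T>0$. Reparametrize the paths on $[0,1]$, and then replace $v$ by $v/\lambda(t)$. This gives
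$$\lambda(t)S_t(x)=\sup_{v\in L^2([0,1])}\Big\{\omega(x,\bar v)-\int_0^1H^\#(v)-\frac{\Delta(v)}{\lambda(t)}\Big\}.$$
By (9), the right side is at most $H(x)$ and is nonincreasing in $t$. So $S_t$ is finite, and
$$\limsup_{\delta\downarrow0}\frac{S_{t+\delta}(x)-S_t(x)}\delta\le-\frac{\lambda'(t)}{\lambda(t)}S_t(x)=\frac{T}{t(T-t)}S_t(x). \tag{11}$$

Now extend $v\in L^2([0,t])$ by a constant vector $e$ on an interval of length $\delta$, placed either after or before $[0,t]$. This changes $Q$ by $\pm\frac\delta2\omega(\bar v,e)$. Hence
$$S_{t+\delta}(x)\ge S_t\big(x\mp\tfrac\delta2e\big)+\delta\big(\omega(x,e)-H^\#(e)\big).$$
If $y\in\frac12J\partial S_t(x)$, the subgradient inequality gives $S_t(x\mp\frac\delta2e)\ge S_t(x)\pm\delta\,\omega(y,e)$. Taking the supremum over $e$, we obtain
$$S_{t+\delta}(x)-S_t(x)\ge\delta H(x\pm y).$$
Together with (11), this proves the lemma for $S=S_{T/2}$. ∎

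**Lemma 8.** *Suppose $K=-K$, and let $B=\{p:(0,p)\in K\}$. For every $0<\kappa<1$ there is a smooth function $u:\mathbb R^n\to\mathbb R$ such that*
$$\kappa\,(q,\nabla u(q))\in K\qquad\text{for all }q\in\tfrac T2B^\circ .$$

*Proof.* Let $S$ be as in Lemma 7. We first prove the following claim.

*If $y\in\frac12J\partial S(x)$, $x-y=(0,p')$ and $x+y=(q,p)$ with $q\in\frac T2B^\circ$, then $x+y\in K$.*

Put $m=4S(x)/T$. By (10), $p'\in\sqrt m\,B$. Euler's identity for $S$ gives $\omega(x,y)=S(x)$. Therefore
$$\frac T2m=2\omega(x,y)=\omega(x-y,x+y)=-\langle p',q\rangle\le\frac T2\sqrt m .$$
So $m\le1$, and (10) gives $H(x+y)\le1$. This proves the claim.

Now let $S^\varepsilon=S*\varphi_\varepsilon+\varepsilon|x|^2$, where $\varphi_\varepsilon$ is a standard even mollifier. These functions are smooth and have positive definite Hessians. They satisfy $S^\varepsilon\ge S\ge\frac T2H$, and they converge locally uniformly to $S$. Define
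$$u_\varepsilon(q)=\min_p\big(S^\varepsilon(q/2,p)+\langle q,p\rangle\big).$$
The minimizer $p_\varepsilon(q)$ is unique and depends smoothly on $q$. Put
$$x_\varepsilon=(q/2,p_\varepsilon(q)),\qquad y_\varepsilon=\tfrac12J\nabla S^\varepsilon(x_\varepsilon).$$
We have $\partial_pS^\varepsilon(x_\varepsilon)=-q$ and $\nabla u_\varepsilon(q)=\frac12\partial_qS^\varepsilon(x_\varepsilon)+p_\varepsilon(q)$. Hence
$$x_\varepsilon-y_\varepsilon\in\{0\}\times\mathbb R^n,\qquad x_\varepsilon+y_\varepsilon=(q,\nabla u_\varepsilon(q)).$$

Comparing the minimizer with $p=0$ gives
$$\tfrac T2H(x_\varepsilon)+\langle q,p_\varepsilon(q)\rangle\le S^\varepsilon(q/2,0).$$
So $x_\varepsilon$ is bounded, uniformly for $q\in\frac T2B^\circ$ and $\varepsilon\le1$. Then $y_\varepsilon$ is also bounded, since $S$ is locally Lipschitz.

The subgradient inequality passes to limits. So every limit point $(x,y)$ of $(x_\varepsilon,y_\varepsilon)$, as $\varepsilon\to0$ and $q$ varies in $\frac T2B^\circ$, satisfies the hypotheses of the claim. By compactness, for small $\varepsilon$ the graph of $\nabla u_\varepsilon$ over $\frac T2B^\circ$ lies in the neighbourhood $\kappa^{-1}K$ of $K$. ∎

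*Proof of Theorem 2.* Take $u$ from Lemma 8, and put $\tilde u(q)=(\kappa/2)^2u(2q/\kappa)$. For $q\in\frac T2B^\circ$ and $p\in B$, the shear defined by $\tilde u$ sends $\frac\kappa2(q,p)$ to
$$\tfrac12\,\kappa(q,\nabla u(q))+\tfrac12\,\kappa(0,p)\in K .$$
So it maps $\kappa(\frac T4B^\circ\times\frac12B)$ into $K$. By (1) and scaling, this product has Gromov width $4\kappa^2\cdot T/8$. Letting $\kappa\to1$, we obtain
$$c_G(K)\ge\tfrac12c^{-I}(K)\qquad\text{whenever }K=-K. \tag{12}$$

If $z(1)=-z(0)$, then $z$ followed by $-z$ is a loop with twice the length and twice the action. So (3) gives $c\le2T$. Hence $\frac c8B^\circ\subset\frac T4B^\circ$, which proves the first assertion. Theorem 1 and (12) give $c_Z(K)=c\le2T\le4c_G(K)$. ∎

## 6. Proof of Theorem 3

We first show that the twisted capacity for a point reflection measures how deep the point lies in $K$.

**Lemma 9.** *For $x\in\operatorname{int}K$,*
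$$c^{-I}(K-x)=\min\{c_{EHZ}(K\cap E):E\text{ a closed half-space containing }x\}.$$
*By Theorem 1, the same formula holds with $c_Z$ in place of $c_{EHZ}$.*

*Proof.* Assume $x=0$. Let $z$ attain the minimum in (3) for $\Psi=-I$. Put $E=\{\omega(\cdot,z(0))\le0\}$; if $z(0)=0$, take any half-space containing $0$. Close up $z$ by the segment from $-z(0)$ to $z(0)$. This segment has zero action and zero $\ell_{K\cap E}$-length. Since $0\le h_{K\cap E}\le h_K$, formula (3) gives $c_{EHZ}(K\cap E)\le c^{-I}(K)$.

For the opposite inequality, by monotonicity it suffices to consider $E=\{\omega(\cdot,e)\le0\}$ with $e\ne0$. Lagrange duality gives
$$h_{K\cap E}(v)=\min_{\lambda\ge0}h_K(v-\lambda e).$$
Take any closed polygon of positive action. Write its edges as $w_j+\lambda_je$, with $\lambda_j\ge0$, so that its $\ell_{K\cap E}$-length is $\sum h_K(w_j)$.

Since $\omega(e,e)=0$, the action is an affine function of $(\lambda_j)$ when $\Lambda=\sum\lambda_j$ is fixed. So, without decreasing the action, we may put all of $\Lambda$ on a single edge. We may then split that edge into $w_j$ and $\Lambda e$, in one of the two orders, again without decreasing the action.

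Translate the polygon so that the edge $\Lambda e$ is centred at $0$, and delete that edge. What remains is a path with opposite endpoints. Its $\ell_K$-length is $\sum h_K(w_j)$, and its action is at least that of the original polygon. Polygons are dense among loops in $W^{1,1}$, so (3) gives $c^{-I}(K)\le c_{EHZ}(K\cap E)$. ∎

We next find a deep point by following the classical proof of the centerpoint theorem. We use Haim-Kislev's theorem on hyperplane cuts [HK]: if $E$ and $E'$ are the two closed half-spaces bounded by a hyperplane, then every convex body $C$ satisfies
$$c_{EHZ}(C)\le c_{EHZ}(C\cap E)+c_{EHZ}(C\cap E'). \tag{13}$$
Here a convex set with empty interior is given capacity $0$.

**Lemma 10.** *If $0<\theta<c_{EHZ}(K)/(2n+1)$, then some $x\in\operatorname{int}K$ satisfies $c^{-I}(K-x)\ge\theta$.*

*Proof.* Choose a convex body $K_1\subset\operatorname{int}K$ with $c_{EHZ}(K_1)>(2n+1)\theta$. Let $\mathcal E$ be the family of closed half-spaces $E$ with $c_{EHZ}(K\cap E)<\theta$. For $E_1,\dots,E_{2n+1}\in\mathcal E$, repeated use of (13) gives
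$$c_{EHZ}(K_1\cap E_1'\cap\dots\cap E'_{2n+1})\ge c_{EHZ}(K_1)-(2n+1)\theta>0 .$$
By Helly's theorem, the compact convex sets $K_1\cap E'$, for $E\in\mathcal E$, have a common point $x$.

This point lies in the interior of no member of $\mathcal E$. It cannot lie on the boundary of a member either. If it did, then by Hausdorff continuity of $c_{EHZ}$ on convex bodies, a slightly larger half-space would also belong to $\mathcal E$. Now apply Lemma 9. ∎

*Proof of Theorem 3.* Take $\theta$ and $x$ as in Lemma 10, and translate so that $x=0$.

Let $v,w$ lie in $W=\{h_K\le1\}$. The path with edges $v,w$ and opposite endpoints has length at most $2$ and action $\frac12\omega(v,w)$. By (3), applied in both orders, $|\omega(v,w)|\le2/\theta$.

Put $K_0=K\cap(-K)$. The unit ball of $h_{K_0}$ is the convex hull of $W\cup(-W)$. Hence
$$|\omega(v,w)|\le\frac2\theta\,h_{K_0}(v)\,h_{K_0}(w)\qquad\text{for all }v,w .$$
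Every path with $z(1)=-z(0)$ therefore satisfies
$$A(z)=Q(\dot z)\le\frac{\ell_{K_0}(z)^2}{2\theta}.$$
By (3), $c^{-I}(K_0)\ge\theta/2$. By (12),
$$c_G(K)\ge c_G(K_0)\ge\theta/4 .$$
Let $\theta\to c_{EHZ}(K)/(2n+1)$ and apply Theorem 1. ∎
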